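\documentclass[leqno]{article}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Rows}{\mathcal{R}}
\newcommand{\Cols}{\mathcal{C}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
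\DeclareMathOperator{\SL}{SL}

\title{\Large Equal entropy factors of shifts of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine when one irreducible shift of finite type factors onto another of the same entropy.
As an application, we show that the Equal Entropy Factors Conjecture is false in general, and true for mixing shifts when the target has a fixed point.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Between mixing shifts of finite type of different entropies, the existence of a factor map is well understood: by a theorem of Boyle \cite{Boyle83}, the larger shift factors onto the smaller one as soon as their periodic points allow it.
When the entropies agree, factor maps are finite-to-one, and there are algebraic obstructions as well.

Let $A$ and $B$ be primitive nonnegative integer matrices with the same spectral radius.
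Write $X_A$, $X_B$ for their edge shifts and $G_A$, $G_B$ for their dimension modules.
Two conditions are known to be necessary for $X_A$ to factor onto $X_B$:
\begin{enumerate}
\item[(P)] If $\tr B^n=0$, then $\tr A^n=0$.
\item[(D)] The module $G_B$ is a quotient of a closed submodule of $G_A$.
\end{enumerate}
The first is obvious, and the second is due to Kitchens, Marcus, and Trow \cite{KMT}.
The \emph{Equal Entropy Factors Conjecture} \cite{Boyle08} predicts that together they are sufficient.

In this article we show that the prediction misses exactly one obstruction, which couples the two conditions.
Our main result combines Proposition~\ref{prop:necessity} and Theorem~\ref{thm:sufficiency}.
For a submodule $H\subset G_A$, we write $\tr_n(H)$ for the trace of $A^n$ on $H\otimes\QQ$.

\begin{theorem}\label{thm:main}
Let $A$ and $B$ be primitive nonnegative integer matrices with the same spectral radius.
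Then $X_A$ factors onto $X_B$ if and only if \textup{(P)} holds and there is a closed submodule $H\subset G_A$ such that:
\begin{enumerate}
\item[\textup{(1)}] The module $G_B$ is a quotient of $H$.
\item[\textup{(2)}] If $\tr B^n=0$, then $\tr_n(H)=0$.
\end{enumerate}
\end{theorem}

Necessity is elementary: the submodule attached to a factor map comes from a lattice that is graded by the vertices of $B$.
Sufficiency takes more work.
One would like to pass through a shift with dimension module $H$, but the traces of $H$ can be negative, and then no such shift exists.
We instead build an extension of $X_B$ whose dimension module is all of $G_A$.
We first adjust its short periodic orbits by hand, and then correct the module by changing the extension along long words.

The case of irreducible shifts reduces to Theorem~\ref{thm:main}; see \S\ref{subsec:irreducible}.
For the conjecture, the outcome is as follows.

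\begin{corollary}[Corollaries~\ref{cor:fixed} and~\ref{cor:counterexample}]
If $\tr B>0$, then $X_A$ factors onto $X_B$ if and only if \textup{(D)} holds.
On the other hand, the primitive matrices
\begin{equation}\label{eq:example}
A=\begin{pmatrix}0&1&0&0&2\\1&0&0&0&2\\0&0&0&1&3\\0&0&1&0&1\\1&1&2&0&0\end{pmatrix}
\qquad\text{and}\qquad
B=\begin{pmatrix}0&1&3\\1&0&1\\3&1&0\end{pmatrix}
\end{equation}
have the same spectral radius and satisfy \textup{(P)} and \textup{(D)}, but $X_A$ does not factor onto $X_B$.
\end{corollary}

\subsection{Related work}

Boyle, Marcus, and Trow \cite{BMT} related closing factor maps between high powers of shifts to quotients of dimension modules.
Ashley \cite{Ashley} then solved the existence problem for right or left closing maps between the shifts themselves.
Kitchens, Marcus, and Trow \cite{KMT} treated arbitrary factor maps between high powers.
These are the closest results that we know of.
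We use a special case of Ashley's theorem, stated in Recollection~\ref{rec:Ashley}.

Several of our tools come from elsewhere.
Treating finitely many factors $1-t^n$ of a zeta function separately and absorbing the others in high degree is the strategy of Kim, Ormes, and Roush \cite{KOR}.
Positive row operations on polynomial matrices are developed in \cite{BW}.
The systems of rows and columns in \S\ref{sec:frames} are modeled on those of unambiguous automata \cite{BPR}.
Section~\ref{sec:words} combines the automaton of Aho and Corasick \cite{AC} with an expansion in the style of Goulden and Jackson \cite{GJ}, and the rounding argument in \S\ref{sec:series} is adapted from Harbater \cite{Harbater}.

\subsection{Linear overview}

In \S\ref{sec:obstruction}, we establish the new obstruction.
In \S\ref{sec:frames}, we introduce a class of matrices whose products never vanish; this is what makes our maps surjective.
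In \S\ref{sec:words}, we compute how a dimension module changes when such matrices are modified along a set of words.
In \S\ref{sec:construction}, we construct the factor maps, using one fact about matrices of power series that is proved in \S\ref{sec:series}.
Section~\ref{sec:applications} contains the counterexample and the other applications.

\subsection{Notational conventions}

Matrices act on row vectors from the right.
The \emph{dimension module} of a $d\times d$ integer matrix $A$ is the $\ZZ[t^{\pm1}]$-module
\[
G_A=\coker(I-tA)=\varinjlim\bigl(\ZZ^d\xrightarrow{A}\ZZ^d\xrightarrow{A}\cdots\bigr).
\]
Thus $t^{-1}$ acts as $A$.
A submodule is \emph{closed} if the quotient by it is a torsion-free abelian group.

A \emph{graph} is a finite directed graph in which each edge $e$ has a positive integer length $|e|$.
The length of a path is the sum of the lengths of its edges.
We identify a graph with the polynomial matrix $\Lambda$ whose $(v,v')$ entry is the sum of $t^{|e|}$ over the edges from $v$ to $v'$.
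Subdividing into edges of length one gives an edge shift $X_\Lambda$.
Eliminating the new vertices shows that its dimension module is $G_\Lambda=\coker(I-\Lambda)$, taken over $\ZZ[t^{\pm1}]$.
An integer matrix $A$ corresponds to the graph $tA$.
An \emph{orbit} of a graph is a closed path that is not a proper power, up to rotation.

\section{A trace obstruction}\label{sec:obstruction}

In this section, we prove that the conditions of Theorem~\ref{thm:main} are necessary.
The existence of a submodule satisfying (1) is the theorem of Kitchens, Marcus, and Trow \cite{KMT}.
We give a construction in full because we need to read off its traces.

\begin{proposition}\label{prop:necessity}
Let $A$ and $B$ be primitive with the same spectral radius $\lambda$.
If $X_A$ factors onto $X_B$, then some closed submodule $H\subset G_A$ satisfies conditions \textup{(1)} and \textup{(2)} of Theorem~\ref{thm:main}.
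\end{proposition}

\begin{proof}
After passing to a higher block presentation of $X_A$, which does not change $G_A$, we may assume that the factor map is induced by a homomorphism of graphs.
Let $Q_v$ be the set of vertices of $A$ over a vertex $v$ of $B$.
For a path $w$ from $v$ to $v'$, let $M_w$ be the $Q_v\times Q_{v'}$ matrix that counts lifts of $w$.
Then $A^n=\sum_{|w|=n}M_w$.
Since the entropies agree, distinct lifts of a path cannot share both endpoints \cite[Theorem 8.1.16]{LM}.
So the entries of $M_w$ are $0$ or $1$, and only finitely many vectors occur as rows of the matrices $M_w$.

Let $\alpha$ and $\beta$ be positive right eigenvectors of $A$ and $B$.
For $\xi\in\QQ^{Q_v}$, put $\ell(\xi)=\xi\alpha/\beta_v$.
Then
\[
\ell(\xi)=\sum_{e\colon v\to v'}\frac{\beta_{v'}}{\lambda\beta_v}\,\ell(\xi M_e),
\]
where the sum runs over all edges leaving $v$.
The weights are positive and add up to $1$.
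Among all rows of all the $M_w$, consider those on which $\ell$ is largest, and rescale $\alpha$ so that this largest value is $1$.
By the displayed identity, if $\xi\in\ZZ^{Q_v}$ is such a row, then so is $\xi M_e$ for every edge $e$ leaving $v$.
In particular, there are such rows over every vertex.

Let $L_v$ be the intersection of $\ZZ^{Q_v}$ with the rational span of the maximizing rows over $v$.
For an edge $e\colon v\to v'$, we have $L_vM_e\subset L_{v'}$, and $\ell(\xi M_e)=\ell(\xi)$ for $\xi\in L_v$.
Hence the infinite cyclic groups $\ell(L_v)\subset\QQ$ increase along edges, so they are all equal.
Identifying them with $\ZZ$, we obtain a surjection
\[
L=\bigoplus_v L_v\longrightarrow\bigoplus_v\ZZ
\]
that intertwines $A$ and $B$.
Since $L$ is saturated, its direct limit under $A$ is a closed submodule $H\subset G_A$ that surjects onto $G_B$.

Finally, $\tr_n(H)$ is the trace of $A^n$ on $L$.
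If $B$ has no closed path of length $n$, then $A^n$ carries each $L_v$ into $\bigoplus_{v'\neq v}L_{v'}$, so this trace vanishes.
\end{proof}

\section{Frames and admissible matrices}\label{sec:frames}

In this section, we describe the fibers of the extensions that we are going to build.

\begin{definition}
A \emph{frame} $P$ consists of a finite set $Q$, a nonempty set $\Rows$ of row vectors in $\{0,1\}^Q$, and a nonempty set $\Cols$ of column vectors in $\{0,1\}^Q$, such that:
\begin{enumerate}
\item[(1)] We have $rc=1$ for all $r\in\Rows$ and $c\in\Cols$.
\item[(2)] Each $q\in Q$ lies in the support of some $r\in\Rows$ and of some $c\in\Cols$.
\item[(3)] The differences of elements of $\Rows$ generate the group of integer rows annihilating $\Cols$, and the differences of elements of $\Cols$ generate the group of integer columns annihilating $\Rows$.
\end{enumerate}
\end{definition}

\begin{notation}
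Given a frame $P$, put
\[
V_1=\{\xi\in\ZZ^Q:\xi c=0\text{ for all }c\in\Cols\},\qquad
S=\{\xi\in\ZZ^Q:\xi c\text{ is independent of }c\in\Cols\},
\]
and $V_2=\ZZ^Q/S$.
For any $r\in\Rows$ we have $S=V_1\oplus\ZZ r$, and this is the span of $\Rows$.
So $\ZZ^Q$ has a filtration with free quotients $V_1$, $\ZZ$, and $V_2$.
The columns annihilating $V_1$ are spanned by $\Cols$, and the dual of $V_2$ is spanned by the differences of elements of $\Cols$.
\end{notation}

\begin{definition}
Let $P$ and $P'$ be frames.
An integer $Q\times Q'$ matrix $M$ is \emph{admissible} if it is nonnegative and $rMc'=1$ for all $r\in\Rows$ and $c'\in\Cols'$.
An integer matrix $D$ is \emph{null} if $rDc'=0$ for all such $r$ and $c'$.
A \emph{reset} is a matrix $cr'$ with $c\in\Cols$ and $r'\in\Rows'$.
\end{definition}

\begin{observation}
The admissible matrices are the nonnegative ones that preserve the filtrations and induce the identity on the middle quotient $\ZZ$.
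In particular, a product of admissible matrices is admissible, and hence nonzero.
The null matrices are those that preserve the filtrations and induce zero on $\ZZ$.
Resets are admissible and induce zero on $V_1$ and $V_2$.
\end{observation}

\begin{example}\label{ex:moves}
Let $c,\bar c\in\Cols$ and $r',\bar r'\in\Rows'$.
Let $q$ lie in the support of $c$, and $q'$ in the support of $r'$.
Writing $\mathbf{1}_q$ for a standard column vector, the matrices
\[
cr'+\mathbf{1}_q(\bar r'-r')\qquad\text{and}\qquad cr'+(\bar c-c)\mathbf{1}_{q'}^{\mathsf T}
\]
are admissible.
The first induces $\xi\mapsto\xi_q(\bar r'-r')$ on $V_1$ and zero on $V_2$.
The second induces zero on $V_1$ and $\xi\mapsto\xi(\bar c-c)\mathbf{1}_{q'}^{\mathsf T}$ on $V_2$.
Interchanging $r'$ with $\bar r'$ in the first, or $c$ with $\bar c$ in the second, changes the sign of the induced map.
\end{example}

\begin{lemma}\label{lem:null}
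Fix frames $P$ and $P'$, and a norm on $Q\times Q'$ matrices.
There is a constant $C$ such that every null matrix $D$ is a sum of at most $C\|D\|$ matrices of the form $M-cr'$, with $M$ admissible and $cr'$ a reset.
\end{lemma}

\begin{proof}
It suffices to show that every null matrix is some such sum; we then apply this to the elements of a basis of the group of null matrices and to their negatives.
The induced maps of Example~\ref{ex:moves} generate $\Hom(V_1,V_1')\oplus\Hom(V_2,V_2')$ as a monoid.
So we may assume that $D$ kills $V_1$ and has image in $S'$.
Then $D$ is an integer combination of resets.
Since $D$ is null, the coefficients add up to zero, so $D$ is a sum of differences of resets.
\end{proof}

\begin{construction}\label{con:sums}
There is a unique frame $\pt$ on a one-point set.
Given frames $P$ and $P'$, let $P\oplus P'$ have underlying set $Q\sqcup Q'$, rows $(r,0)$ and $(0,r')$, and columns $(c,c')$.
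This is again a frame.
Indeed, if $(\xi,\xi')$ annihilates all columns, then $\xi\in kr+V_1$ and $\xi'\in-kr'+V_1'$ for some integer $k$, and the other conditions are immediate.

For a finite sum $P=\bigoplus_{j\in J}P_j$, we have $V_2(P)=\bigoplus_jV_2(P_j)$ and an exact sequence
\begin{equation}\label{eq:sum}
0\longrightarrow\bigoplus_jV_1(P_j)\longrightarrow V_1(P)\longrightarrow\ker(\ZZ^J\to\ZZ)\longrightarrow0.
\end{equation}
Interchanging rows and columns gives the transposed frame $P^{\mathsf T}$, whose groups $V_1$ and $V_2$ are dual to $V_2(P)$ and $V_1(P)$.
We put $P\boxplus P'=(P^{\mathsf T}\oplus P'^{\mathsf T})^{\mathsf T}$.
\end{construction}

\begin{definition}
A \emph{representation} $M$ of a graph $\Lambda$ assigns a frame $P_v=(Q_v,\Rows_v,\Cols_v)$ to each vertex $v$, and an admissible matrix $M_e$ from $P_v$ to $P_{v'}$ to each edge $e\colon v\to v'$.
We write $\Lambda_M=\sum_et^{|e|}M_e$, a square matrix indexed by $\bigsqcup_vQ_v$.
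\end{definition}

The matrix $\Lambda_M$ is block triangular for the direct sum of the filtrations, and its middle block is $\Lambda$.
We call the other two diagonal blocks its $V_1$-block and its $V_2$-block.

\section{Modifying a representation along words}\label{sec:words}

The goal of this section is to add terms to $\Lambda_M$ that may have negative entries, and still obtain an extension of $X_\Lambda$.

\begin{notation}
Let $M$ be a representation of $\Lambda$.
Let $W$ be a finite set of paths with at least two edges each, which we call \emph{words}.
Suppose that for each word $w$ from $v$ to $v'$ we are given a null matrix $D_w$ from $P_v$ to $P_{v'}$.
For a path $y$, consider all factorizations of $y$ into edges and words.
For each one, multiply the corresponding matrices $M_e$ and $D_w$ in order, and let $\Mt_y$ be the sum of these products.
An empty path gets the identity matrix.
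Note that $\Mt_{xy}=\Mt_x\Mt_y$ unless an occurrence of a word in $xy$ meets both $x$ and $y$.
\end{notation}

\begin{proposition}\label{prop:words}
Assume the following.
\begin{enumerate}
\item[\textup{(1)}] No nonempty proper suffix of a word is a proper prefix of a word.
\item[\textup{(2)}] The matrix $\Mt_w$ is admissible for every word $w$.
\item[\textup{(3)}] For all vertices $v$, $v'$ and all $c\in\Cols_v$, $r\in\Rows_{v'}$, there is a path $p$ from $v$ to $v'$ with the following property.
For every path $x$ ending at $v$, we have $\Mt_{xp}=\Mt_x\,cr$, and no nonempty suffix of $xp$ is a proper prefix of a word.
\end{enumerate}
Then $X_\Lambda$ is a factor of an irreducible shift of finite type whose dimension module is
\[
\coker\Bigl(I-\Lambda_M-\sum_{w\in W}t^{|w|}D_w\Bigr).
\]
\end{proposition}

\begin{proof}
By (1), two occurrences of words in a path are disjoint or nested.
Cutting a path $y$ into its maximal occurrences and the remaining edges, we deduce from (2) that $\Mt_y$ is admissible.

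A \emph{node} is a proper prefix of a word, or the empty path at any vertex.
Define a graph $\widetilde\Lambda$ as follows.
Its vertices are the pairs $(u,q)$, where $u$ is a node, starting at $v$ say, and $q\in Q_v$.
For a node $u$ and an edge $e$ following it, write $ue=xu'$, where $u'$ is the longest suffix of $ue$ that is a node.
We draw $(\Mt_x)_{qq'}$ edges from $(u,q)$ to $(u',q')$, each with length $|e|$ and label $e$.
Products of admissible matrices are nonzero, so every finite path of $\Lambda$ is the label of a path of $\widetilde\Lambda$.
By compactness, the labeling defines a surjection $X_{\widetilde\Lambda}\to X_\Lambda$.

Next we compute the dimension module.
Write $[u,\xi]$ for the row vector $\xi$ placed at the node $u$, and $\emptyset$ for an empty path.
For each edge $e$, define an integer matrix $N_e$ by declaring $[u,\xi]N_e$ to be the sum of those of the following terms that apply:
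\[
[ue,\xi]\ \text{ if $ue$ is a node},\qquad
[\emptyset,\xi D_{ue}]\ \text{ if $ue$ is a word},\qquad
[\emptyset,\xi M_e]\ \text{ if $u$ is empty}.
\]
It is zero if $e$ does not follow $u$.
For a path $y$, put
\[
T_y(\xi)=\sum_{\substack{y=xu\\ u\text{ a node}}}[u,\xi\Mt_x].
\]
Sorting the factorizations of $ye$ by their last factor gives
\begin{equation}\label{eq:step}
T_y(\xi)N_e=T_{ye}(\xi).
\end{equation}
Now write $y=xu$ with $u$ the longest suffix that is a node.
By (1), no occurrence of a word in $y$ meets both $x$ and $u$.
Therefore
\begin{equation}\label{eq:cut}
T_y(\xi)=T_u(\xi\Mt_x).
\end{equation}
The map $[u,\xi]\mapsto T_u(\xi)$ is unitriangular, hence invertible over $\ZZ$.
By \eqref{eq:step} and \eqref{eq:cut}, it conjugates the adjacency matrix of the edges labeled $e$ into $N_e$, and so it conjugates $\widetilde\Lambda$ into $\sum_et^{|e|}N_e$.
The block of the latter matrix on the nonempty nodes is nilpotent.
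Eliminating these nodes from $I-\sum_et^{|e|}N_e$ leaves $I-\Lambda_M-\sum_wt^{|w|}D_w$, as required.

It remains to arrange irreducibility.
By \eqref{eq:step} and \eqref{eq:cut} again, reading $y=xu$ as above from an empty node leads to the node $u$, and the lifts of $y$ are counted by $\Mt_x$.
So (3) shows that all vertices over empty nodes lie in one strongly connected component $Z$.
Every vertex $(u,q)$ is reached from $(\emptyset,q)$ by the unique lift of $u$.
Suppose that arbitrarily long paths start at $(u,q)$.
Then row $q$ of $\Mt_x$ is nonzero for some path $x$ beginning with $u$.
For a suitable choice of $c$ in (3), row $q$ of $\Mt_{xp}$ is nonzero as well, and so $(u,q)\in Z$.
Thus the vertices outside $Z$ start only paths of bounded length.
Deleting them changes neither the shift nor its dimension module.
\end{proof}

\section{Constructing factor maps}\label{sec:construction}

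In this section, we prove the remaining half of Theorem~\ref{thm:main}.
The last step uses Proposition~\ref{prop:elementary}, whose proof is analytic and is given in the next section.

\begin{theorem}\label{thm:sufficiency}
Let $A$ and $B$ be primitive with the same spectral radius $\lambda$.
Assume that \textup{(P)} holds, and that a closed submodule $H\subset G_A$ satisfies conditions \textup{(1)} and \textup{(2)} of Theorem~\ref{thm:main}.
Then $X_A$ factors onto $X_B$.
\end{theorem}

\begin{recollection}\label{rec:Ashley}
Ashley \cite{Ashley} proved that a mixing shift of finite type factors onto another of the same entropy, by a closing map, if (P) holds and the dimension module of the target is a quotient of that of the source.
We only need the following case: \emph{two mixing shifts of finite type with isomorphic dimension modules factor onto each other}.
Here (P) is automatic.
The order on the modules plays no role, because for primitive matrices an isomorphism preserves it up to sign.
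\end{recollection}

So we are free to replace $B$ by any mixing graph with the same dimension module, and it suffices to find \emph{some} mixing extension with dimension module $G_A$.
If $\lambda=1$, both shifts are points, so we assume that $\lambda>1$.

\begin{notation}\label{ntn:setup}
Let $d$ be the size of $A$, and let $H_1$ be the kernel of a surjection $H\to G_B$.
The preimages of $H_1$ and $H$ in $\ZZ^d$ are saturated.
Hence $H_1\cong G_{K_1}$ and $G_A/H\cong G_{K_2}$ for integer matrices $K_1$ and $K_2$ of size at most $d$.
Write
\[
f_i=\det(I-tK_i)=\prod_{n\geq1}(1-t^n)^{\varepsilon_i(n)},
\qquad\text{so that}\qquad
\tr K_i^n=\sum_{k\mid n}k\,\varepsilon_i(k).
\]
The exponents $\varepsilon_i(n)$ are integers, and $\det(I-tA)=f_1f_2\det(I-tB)$.
If $o_A(n)$ and $o_B(n)$ denote the numbers of orbits of length $n$, then
\begin{equation}\label{eq:orbits}
o_B(n)+\varepsilon_1(n)+\varepsilon_2(n)=o_A(n)\geq0.
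\end{equation}
If $\tr B^n=0$, then $\tr B^k=0$ for all $k\mid n$.
Our hypotheses then give $\tr K_i^k=0$ for all $k\mid n$.
Therefore
\begin{equation}\label{eq:vanishing}
\tr B^n=0\quad\Longrightarrow\quad\varepsilon_1(n)=\varepsilon_2(n)=0.
\end{equation}

Since $A$ is primitive, the eigenvalues of $K_1$ and $K_2$ have modulus less than $\lambda$.
Fix numbers $1/\lambda<\rho_0<\rho<1$ such that $f_1f_2$ has no zero in the disc $|t|\leq\rho$.
By M\"obius inversion, $\sum_n|\varepsilon_i(n)|\rho^n<\infty$.
\end{notation}

\subsection{Markers}

We begin by choosing a presentation of the target in which some edges can be set aside.

\begin{lemma}\label{lem:markers}
There is a mixing graph $\Lambda^\circ$ of entropy greater than $\log(1/\rho_0)$ with the following property.
For every $N_0$, one can add edges to $\Lambda^\circ$ so as to obtain a graph $\Lambda$ with $G_\Lambda\cong G_B$, in such a way that the new edges include four loops of length greater than $N_0$ at every vertex.
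\end{lemma}

\begin{proof}
We start from $\Lambda=tB$ and apply moves that preserve irreducibility, as well as the cokernel and the determinant of $I-\Lambda$.
A vertex without a loop can be removed by composing its incoming and outgoing edges.
So we may assume that every vertex has a loop.
If only one vertex is left, write $\Lambda=x+y$ with $x$ and $y$ nonzero and nonnegative, and replace $\Lambda$ by $\left(\begin{smallmatrix}x&y\\x&y\end{smallmatrix}\right)$.

Let $i\neq j$, and let $x$ and $y$ be the monomials of an edge from $i$ to $j$ and of a loop at $j$.
Add $x(1+y+\dots+y^{k-1})$ times row $j$ of $I-\Lambda$ to row $i$.
This replaces the edge $x$ by an edge $xy^k$.
In addition, for every edge $z$ leaving $j$ other than the chosen loop, it creates edges $xz,xyz,\dots,xy^{k-1}z$ from $i$ to the endpoint of $z$.
Using such moves, we first join all pairs of vertices, then put two loops at every vertex, and then obtain at least two edges from every vertex to every vertex.
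Call the result $\Lambda_0$.

For each $i$, choose $j$, $x$, and $y$ as above in $\Lambda_0$.
Perform the corresponding moves one after another, all with the same $k\leq\infty$, and call the result $\Lambda_k$.
Then $\Lambda_k\equiv\Lambda_\infty$ modulo $t^k$.
Every entry of $\Lambda_\infty$ is a nonnegative series with infinitely many terms, and
\[
I-\Lambda_\infty=E\,(I-\Lambda_0),
\]
where $E$ has determinant $1$ and converges for $|t|<1$.
The matrix $\Lambda_0(1/\lambda)$ fixes a positive column $\eta$.
Hence so does $\Lambda_\infty(1/\lambda)$, and therefore $\Lambda_\infty(\rho_0)\eta>\eta$ in every coordinate.
Also, $\det(I-\Lambda_\infty)=\det(I-tB)$ is not a series in $t^p$ for any $p>1$, so the lengths of the closed paths of $\Lambda_\infty$ have no common factor.

A sufficiently long truncation $\Lambda^\circ$ of $\Lambda_\infty$ is thus mixing and satisfies $\Lambda^\circ(\rho_0)\eta>\eta$.
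This inequality gives the bound on the entropy.
Given $N_0$, take $\Lambda=\Lambda_k$ with $k$ large and finite.
\end{proof}

\begin{notation}\label{ntn:markers}
Choose $N_0$ such that for $n>N_0$ the graph $\Lambda^\circ$ has more than $|\varepsilon_1(n)|+|\varepsilon_2(n)|$ orbits of length $n$.
Fix $\Lambda$ as in Lemma~\ref{lem:markers}, and fix a vertex $v_0$.
At each vertex, we call the four loops $\mu_0,\mu_1,\mu_2,\mu_3$ \emph{markers}.
A path or orbit is \emph{unmarked} if it contains no marker.
All orbits of length at most $N_0$ are unmarked, and so are all paths in $\Lambda^\circ$.
Using \eqref{eq:orbits} and \eqref{eq:vanishing}, we conclude:
\begin{enumerate}
\item[(a)] There are at least $-\varepsilon_1(n)-\varepsilon_2(n)$ unmarked orbits of length $n$.
\item[(b)] If $\varepsilon_1(n)$ or $\varepsilon_2(n)$ is nonzero, then the length of some unmarked orbit divides $n$.
\item[(c)] The number of unmarked paths of length $n$ between two given vertices, multiplied by $\rho_0^n$, tends to infinity.
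\end{enumerate}
Finally, choose $N$ so large that for every $n>N$ there are at least $2\rho^{-n}$ closed paths $\mu_3y\mu_0$ at $v_0$ of length $n$ with $y$ unmarked, and so that
\begin{equation}\label{eq:tail}
\Bigl|1-\prod_{n>N}(1-t^n)^{\varepsilon_i(n)}\Bigr|<1\qquad\text{for }|t|\leq\rho\text{ and }i=1,2.
\end{equation}
\end{notation}

\subsection{Short orbits}

We now account for the exponents $\varepsilon_i(n)$ with $n\leq N$.

\begin{lemma}\label{lem:short}
There is a representation $M$ of $\Lambda$ with the following properties.
\begin{enumerate}
\item[\textup{(1)}] Every marker acts by a reset.
\item[\textup{(2)}] The groups $V_1(P_{v_0})$ and $V_2(P_{v_0})$ have rank at least $d$.
There are distinct $r,\bar r\in\Rows_{v_0}$ with $(\bar r-r)M_e=0$ for all edges $e$ leaving $v_0$, and distinct $c,\bar c\in\Cols_{v_0}$ with $M_e(\bar c-c)=0$ for all edges $e$ entering $v_0$.
\item[\textup{(3)}] Let $g_i$ be the determinant of the $V_i$-block of $I-\Lambda_M$.
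Then
\[
f_i/g_i=1-\sum_{n>N}\delta_i(n)t^n
\]
for integers $\delta_i(n)$ with $|\delta_i(n)|\leq\rho^{-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Frames over orbits.}
An automorphism $\sigma$ of a frame is a permutation of $Q$ that preserves $\Rows$ and $\Cols$; its matrix is admissible.
To a frame with an automorphism, attach the pair
\[
\Delta(x)=\bigl(\det(1-x\sigma\mid V_1),\ \det(1-x\sigma\mid V_2)\bigr).
\]
Let $m>N$, and put $\gamma(x)=(1-x^m)/(1-x)$.
By \eqref{eq:sum}, the frame $C_m=\pt^{\oplus m}$ with its cyclic automorphism has $\Delta=(\gamma,1)$.
Its transpose has $\Delta=(1,\gamma)$.

Given $(P,\sigma)$ and $(P',\sigma')$, form the sum of $P$ and $k$ copies of $P'$.
Extend $\sigma$ by permuting these copies cyclically, so that its $k$-th power acts on each as $\sigma'$.
By \eqref{eq:sum}, this multiplies $\Delta(x)$ by $(1-x^k,1)\cdot\Delta'(x^k)$.
If we use $\boxplus$ instead of $\oplus$, the factor is $(1,1-x^k)\cdot\Delta'(x^k)$.
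In particular, we can multiply $\Delta$ by any of
\begin{equation}\label{eq:factors}
(1-x^k,\,1),\qquad(1-x^k,\,\gamma(x^k)),\qquad(\gamma(x^k),\,1-x^k).
\end{equation}

We assign frames with automorphisms $(P_z,\sigma_z)$ to finitely many unmarked orbits $z$, and keep track of $\prod_z\Delta_z(t^{|z|})$.
For each $n\leq N$, use (a) to assign $C_m$ to
\[
s(n)=\max\{0,-\varepsilon_1(n)-\varepsilon_2(n)\}
\]
orbits of length $n$.
All other orbits start out with the frame $\pt$.
The vector $(\varepsilon_1(n)+s(n),\varepsilon_2(n))$ has nonnegative sum, so it is a sum of copies of $(1,0)$, $(1,-1)$, and $(-1,1)$.
For each summand, use (b) to find an unmarked orbit $z$ with $n=k|z|$, and apply the corresponding operation \eqref{eq:factors} to $P_z$.
In the end, the $i$-th component of $\prod_z\Delta_z(t^{|z|})$ is
\begin{equation}\label{eq:g}
\prod_{n\leq N}(1-t^n)^{\varepsilon_i(n)}(1-t^{mn})^{j_i(n)},
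\end{equation}
where the integers $j_i(n)$ do not depend on $m$.
By \eqref{eq:tail}, for large $m$ the quotient of $f_i$ by \eqref{eq:g} differs from $1$ by at most $1$ on the disc $|t|\leq\rho$.
It is also an integer series congruent to $1$ modulo $t^{N+1}$.
Fix such an $m$.
By Cauchy's estimate, (3) will hold if $g_i$ equals \eqref{eq:g}.

\emph{The representation.}
Choose $l\geq1$ so large that a path with $l$ edges running along one of the chosen orbits determines the orbit and the position on it.
A \emph{history} is an unmarked path with at most $l$ edges.
If a history $h$ has $l$ edges and runs along a chosen orbit $z$, put $P_h=P_z$.
To the empty history at $v_0$, assign the frame $\pt^{\oplus(d+1)}\boxplus\pt^{\boxplus d}$, for which both $V_1$ and $V_2$ have rank $d$.
To all other histories, assign $\pt$.
Let $P_v=\bigoplus_hP_h$, summed over the histories ending at $v$.

An edge $e$ following $h$ determines a new history $h'$.
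If $e$ is a marker, then $h'$ is empty.
Otherwise $h'$ is $he$, with its first edge removed if it has more than $l$ edges.
The matrix $M_e$ maps the summand $P_h$ to the summand $P_{h'}$, as follows.
If $he$ has $l+1$ edges and runs along a chosen orbit $z$, we use the identity, except at one fixed position on $z$, where we use $\sigma_z$.
In all other cases we use a reset, whose row factor depends only on $h'$.
The resulting matrices are admissible and satisfy (1).
For (2), take two rows, and two columns, that differ only in the summand of the empty history at $v_0$.

Resets induce zero on $V_1$ and $V_2$.
So the determinant of $I-\Lambda_M$ on $\bigoplus_hV_i(P_h)$ is the $i$-th component of $\prod_z\Delta_z(t^{|z|})$.
For $i=2$, this is the whole block.
For $i=1$, there remains the quotient in \eqref{eq:sum}.
A path with $l$ edges sends all histories at its source to a single history, so it acts as zero on this quotient.
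Hence $\Lambda_M$ is nilpotent there, and the quotient contributes $1$ to the determinant.
\end{proof}

\subsection{Long orbits}\label{subsec:long}

Next, we correct the determinants $g_i$ to $f_i$, at the cost of temporarily using infinitely many words.
A \emph{simple word} is a closed path $\mu_jy\mu_0$ with $j\in\{1,2,3\}$ and $y$ unmarked.
Since markers act by resets, the product $M_w$ of the matrices along a simple word $w$ is a reset.
To \emph{assign} an admissible matrix $M'$ to $w$ means to set $D_w=M'-M_w$.
We make the following assignments, using a different word each time.
\begin{enumerate}
\item[(i)] For each vertex $v$ and each $c\in\Cols_v$, we choose a word $\alpha_c=\mu_1y\mu_0$ at $v$ and assign to it a reset with column factor $c$.
\item[(ii)] For each vertex $v$ and each $r\in\Rows_v$, we choose a word $\beta_r=\mu_2y\mu_0$ at $v$ and assign to it a reset with row factor $r$.
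\item[(iii)] Let $\xi=\bar r-r$ and $\eta=\bar c-c$ be as in Lemma~\ref{lem:short}(2).
After changing signs if necessary, choose $q$ and $q'$ with $\xi_q=\eta_{q'}=1$.
Example~\ref{ex:moves} provides admissible matrices that differ from resets by $\pm\mathbf{1}_q\xi$ and by $\pm\eta\mathbf{1}_{q'}^{\mathsf T}$.
For each $n>N$, we assign a matrix of the first kind to $|\delta_1(n)|$ words $\mu_3y\mu_0$ at $v_0$ of length $n$, and a matrix of the second kind to $|\delta_2(n)|$ such words.
The signs are those of $\delta_1(n)$ and $\delta_2(n)$.
There are enough words by the choice of $N$.
\end{enumerate}

Let $\Ocal\subset\ZZ[[t]]$ be the ring of series with radius of convergence greater than $\rho_0$.
Note that $f_1$ and $f_2$ are units of $\Ocal$.

\begin{lemma}\label{lem:long}
Let $\Psi=I-\Lambda_M-\sum_wt^{|w|}D_w$, summed over the words in \textup{(i)--(iii)}.
Then $\Psi$ is a block triangular matrix over $\Ocal$.
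Its middle block is $I-\Lambda$, and its $V_i$-block has determinant $f_i$.
\end{lemma}

\begin{proof}
The matrices $D_w$ are null and take only finitely many values, and there are $O(\rho^{-n})$ words of length $n$.
This proves everything except the last claim.
The $V_1$-block of $\Psi$ is obtained from that of $I-\Lambda_M$ by subtracting $\sum_n\delta_1(n)t^n\,\mathbf{1}_q\xi$.
Since $\xi\Lambda_M=0$, both blocks preserve the line spanned by $\xi$, and they agree modulo this line.
On the line, $I-\Lambda_M$ acts as $1$, while $\Psi$ acts as $1-\sum_n\delta_1(n)t^n=f_1/g_1$.
So the determinant is $f_1$.
The same argument applies to $\eta$ in the dual of $V_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sufficiency}}

The filtration $H_1\subset H\subset G_A$ has quotients presented by the injective matrices $I-tK_1$, $I-\Lambda$, and $I-tK_2$.
By the horseshoe lemma, $G_A$ is the cokernel of a block triangular matrix $\Phi$ over $\ZZ[t^{\pm1}]$ with these diagonal blocks.
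After conjugating by powers of $t$ on the two outer blocks, we may assume that $\Phi$ has entries in $\ZZ[t]$.
By Lemma~\ref{lem:short}(2), we can pad the outer blocks with identity matrices until they have the same sizes as those of $\Psi$.
Using a basis of $\bigoplus_v\ZZ^{Q_v}$ adapted to the filtration, we then have
\[
\Phi=\begin{pmatrix}\Phi_2&*&*\\0&I-\Lambda&*\\0&0&\Phi_1\end{pmatrix}
\qquad\text{and}\qquad
\Psi=\begin{pmatrix}\Psi_2&*&*\\0&I-\Lambda&*\\0&0&\Psi_1\end{pmatrix},
\]
with $\det\Phi_i=\det\Psi_i=f_i$.

The outer blocks are invertible over $\Ocal$.
So in both matrices, the starred entries can be cleared by multiplying on the left and right by block unitriangular matrices over $\Ocal$.
Moreover, $\Psi_i\Phi_i^{-1}$ has determinant $1$, so Proposition~\ref{prop:elementary} shows that it is a product of elementary matrices.
We conclude that
\[
\Psi=U\Phi U',
\]
where $U$ and $U'$ are finite products of elementary matrices over $\Ocal$, each block triangular with middle block $I$.

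For an integer $L$, delete all terms of degree at least $L$ from the off-diagonal entry of each elementary factor.
This gives matrices $U_L$ and $U_L'$ that are invertible over $\ZZ[t]$.
The polynomial matrix $\Phi_L=U_L\Phi U_L'$ has cokernel $G_A$, is block triangular with middle block $I-\Lambda$, and is congruent to $\Psi$ modulo $t^L$.
Take $L$ larger than the lengths of the words in (i) and (ii), and let $\Psi_L$ be obtained from $\Psi$ by discarding the words in (iii) of length at least $L$.
Then
\[
\Psi_L-\Phi_L=\sum_{n\geq L}t^nE_n
\]
is a polynomial, and the component $E_n^{vv'}$ of $E_n$ from $P_v$ to $P_{v'}$ is null.
The norm $\sum_n|a_n|\rho_0^n$ on $\Ocal$ is submultiplicative and does not increase under truncation.
Hence $\Phi_L$ is bounded in this norm independently of $L$, and so is $\Psi_L$.
That is, $\|E_n\|=O(\rho_0^{-n})$, uniformly in $L$.

By Lemma~\ref{lem:null}, each $E_n^{vv'}$ is a sum of $O(\rho_0^{-n})$ terms $M'-cr$ with $M'$ admissible, again uniformly in $L$.
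For each term, choose a different word
\[
w=\alpha_c\,y\,\beta_r
\]
of length $n$, where $y$ is an unmarked path from $v$ to $v'$, and set $D_w=M'-cr$.
By Notation~\ref{ntn:markers}(c), this is possible once $L$ is large enough.
Let $W$ be the finite set consisting of these words and of the simple words occurring in $\Psi_L$.
By construction,
\[
I-\Lambda_M-\sum_{w\in W}t^{|w|}D_w=\Phi_L.
\]

We check the hypotheses of Proposition~\ref{prop:words}.
Every word begins with $\mu_1$, $\mu_2$, or $\mu_3$.
The only proper suffixes of words that begin in this way are the $\beta_r$, and these are not proper prefixes of words.
This gives (1).
For a simple word $w$, the matrix $\Mt_w$ is the admissible matrix assigned to it.
In a path $p=\alpha_cy\beta_r$ with $y$ unmarked, the only proper occurrences of words are $\alpha_c$ and $\beta_r$, and
\[
\Mt_{\alpha_c}M_y\Mt_{\beta_r}=cr
\]
because $M_y$ is admissible.
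So $\Mt_p=cr+D_p=M'$ if $p\in W$, which gives (2).
For (3), take $p=\alpha_cy\beta_r$ with $y$ so long that $p\notin W$.
Then $\Mt_p=cr$.
Neither $p$ nor $\beta_r$ is a proper prefix of a word, and $\mu_1$ occurs in a word only as its first edge.
Both requirements in (3) follow.

Proposition~\ref{prop:words} now provides an irreducible shift of finite type $Y$ with dimension module $G_A$ that factors onto $X_\Lambda$.
Since $Y$ has the same nonzero spectrum as $A$, it is mixing.
Applying Recollection~\ref{rec:Ashley} twice, we obtain factor maps
\[
X_A\longrightarrow Y\longrightarrow X_\Lambda\longrightarrow X_B.
\]
This completes the proof. \hfill$\square$

\section{Matrices of convergent integer series}\label{sec:series}

In this section, we prove the fact about elementary matrices that was used above.
As before, $0<\rho_0<1$, and $\Ocal$ is the ring of integer power series with radius of convergence greater than $\rho_0$.
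An element of $\Ocal$ with constant term $1$ is a unit if it has no zero in the closed disc $\mathbf{D}=\{|t|\leq\rho_0\}$.

\begin{recollection}
A theorem of P\'al \cite{Pal} says that a continuous real function on $[-\rho_0,\rho_0]$ that vanishes at $0$ is a uniform limit of polynomials in $t\ZZ[t]$.
\end{recollection}

\begin{proposition}\label{prop:elementary}
Every $U\in\SL_k(\Ocal)$ is a product of elementary matrices over $\Ocal$.
\end{proposition}

\begin{proof}
We argue by induction on $k$, the case $k=1$ being trivial.
It suffices to make the upper left entry of $U$ a unit by elementary operations.
Indeed, we can then clear the first row and column.
Since $\mathrm{diag}(a,a^{-1})$ is a product of elementary matrices for every unit $a$, this reduces us to $\SL_{k-1}(\Ocal)$.
Since $\SL_k(\ZZ)$ is generated by elementary matrices, we may also assume that $U(0)=I$.

We first make the upper left entry positive on $[-\rho_0,\rho_0]$.
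Subdividing the homotopy $U(st)$, $0\leq s\leq1$, we write $U$ on this interval as a finite product of continuous matrix functions that are uniformly close to $I$ and equal to $I$ at $0$.
By Gaussian elimination, each of these is a product of a positive diagonal matrix and of elementary matrices whose off-diagonal entries are continuous and vanish at $0$.
Diagonal matrices normalize the elementary ones.
So $U=ED$, where $E$ is a product of such elementary matrices and $D$ is positive and diagonal.
By P\'al's theorem, we can approximate $E$ by a product $E'$ of elementary matrices with off-diagonal entries in $t\ZZ[t]$.
Replacing $U$ by $E'^{-1}U$ achieves our goal and preserves the condition $U(0)=I$.

Let $u_1,\dots,u_k$ be the entries of the first column.
They have no common zero in $\mathbf{D}$, and $u_1$ has only finitely many zeros there, none at $0$.
So for suitable integers $b_j$, the series
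\[
v=t(b_2u_2+\dots+b_ku_k)
\]
has no zero in $\mathbf{D}$ in common with $u_1$.
If $v=0$, then $u_1$ is already a unit.
Otherwise, choose a logarithm of $u_1$ near each of the finitely many zeros of $v$ in $\mathbf{D}$.
Because $u_1$ is positive at the real zeros, these choices can be made compatibly with complex conjugation.
By Hermite interpolation, there is then a real polynomial $p$ with $p(0)=0$ such that $(e^p-u_1)/v$ is holomorphic near $\mathbf{D}$.

For a series $h=\sum_nh_nt^n$ with all $h_n\in[0,1)$, consider
\[
a=\frac{e^{p+vh}-u_1}{v}=\frac{e^p-u_1}{v}+e^p\Bigl(h+\frac{vh^2}{2!}+\frac{v^2h^3}{3!}+\cdots\Bigr).
\]
As $\rho_0<1$, this function is holomorphic near $\mathbf{D}$.
Since $p(0)=v(0)=0$, its $n$-th Taylor coefficient is $h_n$ plus a real number that depends only on $h_0,\dots,h_{n-1}$.
We can therefore choose the $h_n$ one after another so that $a\in\Ocal$.
Then $u_1+av=e^{p+vh}$ is a unit of $\Ocal$, and it is obtained from $u_1$ by elementary row operations.
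\end{proof}

\section{Examples and applications}\label{sec:applications}

In this section, we draw consequences from Theorem~\ref{thm:main}.
We treat targets with a fixed point in \S\ref{subsec:fixed}, the counterexample in \S\ref{subsec:counterexample}, and irreducible shifts in \S\ref{subsec:irreducible}.

\subsection{Targets with a fixed point}\label{subsec:fixed}

\begin{corollary}\label{cor:fixed}
Let $A$ and $B$ be primitive with the same spectral radius, and assume that $\tr B>0$.
Then $X_A$ factors onto $X_B$ if and only if $G_B$ is a quotient of a closed submodule of $G_A$.
\end{corollary}

\begin{proof}
Every power of $B$ has positive trace, so (P) and condition (2) of Theorem~\ref{thm:main} are vacuous.
\end{proof}

\subsection{The counterexample}\label{subsec:counterexample}

This subsection relies only on Proposition~\ref{prop:necessity}.

\begin{corollary}\label{cor:counterexample}
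The matrices \eqref{eq:example} are primitive, have the same spectral radius, and satisfy \textup{(P)} and \textup{(D)}.
There is no factor map from $X_A$ onto $X_B$.
\end{corollary}

\begin{proof}
Both graphs are strongly connected, have no loops, and have closed paths of lengths $2$ and $3$.
This gives primitivity and (P).
The saturated lattice $\{z\in\ZZ^5:z_1=z_2\}$ is invariant under $A$, and
\[
z\longmapsto(z_1+z_3,\ z_1+z_4,\ z_5)
\]
maps it onto $\ZZ^3$, intertwining $A$ and $B$.
This gives (D).
The vectors
\[
x_+=(1,1,-1,-1,0)\qquad\text{and}\qquad x_-=(1,-1,0,0,0)
\]
are left eigenvectors of $A$ with eigenvalues $1$ and $-1$, and their transposes are right eigenvectors.
The characteristic polynomial $\chi=s^3-11s-6$ of $B$ does not vanish at $\pm1$.
So $A$ has characteristic polynomial $(s^2-1)\chi$, and the spectral radii agree.

Suppose that there is a factor map, and let $H$ be as in Proposition~\ref{prop:necessity}.
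The characteristic polynomial of $A$ on $H\otimes\QQ$ is divisible by $\chi$, and $\tr_1(H)=0$.
So this polynomial is $\chi$ or $(s^2-1)\chi$.

In the first case, the surjection $H\to G_B$ is an isomorphism, since $H$ is torsion-free of rank $3$.
As $H$ is closed, it is the direct limit of the lattice of all $z\in\ZZ^5$ orthogonal to $x_+$ and $x_-$.
This lattice has basis $(1,1,2,0,0)$, $(0,0,1,-1,0)$, $(0,0,0,0,1)$, and $A$ acts on it by the matrix $B'$ below.

In the second case, $H=G_A$.
Then $G_B$ is the direct limit of the quotient of $\ZZ^5$ by the saturated lattice $\ZZ x_++\ZZ x_-$.
The first, third, and fifth standard vectors form a basis of this quotient, and $A$ acts on it by the matrix $B''$ below.
\[
B'=\begin{pmatrix}1&-2&10\\0&-1&2\\1&0&0\end{pmatrix},
\qquad
B''=\begin{pmatrix}1&0&2\\2&-1&3\\2&2&0\end{pmatrix}.
\]

Thus $G_B$ is isomorphic to $G_{B'}$ or to $G_{B''}$.
For any square integer matrix $C$, the quotient of $G_C$ by $t^{-1}+3$ is $\coker(C+3I)\otimes\ZZ[\tfrac13]$.
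But the cokernels of $B+3I$, $B'+3I$, and $B''+3I$ are
\[
\ZZ\oplus\ZZ/8,\qquad\ZZ\oplus\ZZ/2,\qquad\text{and}\qquad\ZZ\oplus\ZZ/4,
\]
respectively.
This is a contradiction.
\end{proof}

\begin{example}
For the same matrices and every $n\geq2$, the pair $(A^n,B^n)$ satisfies (D), and $\tr B^n>0$.
By Corollary~\ref{cor:fixed}, the shift $X_{A^n}$ factors onto $X_{B^n}$ for all $n\geq2$, although it does not for $n=1$.
\end{example}

\subsection{Irreducible shifts}\label{subsec:irreducible}

\begin{corollary}
Let $A$ and $B$ be irreducible with the same spectral radius, and let $p$ be the period of $A$.
Then $X_A$ factors onto $X_B$ if and only if the period of $B$ divides $p$, and the conditions of Theorem~\ref{thm:main} hold for some pair of primitive diagonal blocks $A_0$ of $A^p$ and $B_0$ of $B^p$.
\end{corollary}

\begin{proof}
Write $\sigma$ for the shift maps.
The shift $X_A$ has points fixed by $\sigma^{pn}$ for all large $n$, so a factor map forces the period of $B$ to divide $p$.
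The cyclic classes of both shifts are then mixing under $\sigma^p$, and they are presented by the diagonal blocks.
A factor map is finite-to-one and sends a cyclic class of $X_A$ into a cyclic class of $X_B$.
The image has full entropy, so it is the whole class.
Now apply Theorem~\ref{thm:main}.

Conversely, Theorem~\ref{thm:main} gives a factor map $\varphi$ between two cyclic classes that commutes with $\sigma^p$.
Setting $\varphi(\sigma^ix)=\sigma^i\varphi(x)$ for $0\leq i<p$ extends it to a factor map from $X_A$ onto $X_B$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC}
A.~V. Aho and M.~J. Corasick, \emph{Efficient string matching: an aid to bibliographic search}, Comm. ACM \textbf{18} (1975), 333--340.

\bibitem{Ashley}
J.~Ashley, \emph{Resolving factor maps for shifts of finite type with equal entropy}, Ergodic Theory Dynam. Systems \textbf{11} (1991), 219--240.

\bibitem{BPR}
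J.~Berstel, D.~Perrin, and C.~Reutenauer, \emph{Codes and automata}, Cambridge University Press, 2010.

\bibitem{Boyle83}
M.~Boyle, \emph{Lower entropy factors of sofic systems}, Ergodic Theory Dynam. Systems \textbf{3} (1983), 541--557.

\bibitem{Boyle08}
M.~Boyle, \emph{Open problems in symbolic dynamics}, in: Geometric and probabilistic structures in dynamics, Contemp. Math. \textbf{469}, Amer. Math. Soc., 2008, 69--118.

\bibitem{BMT}
M.~Boyle, B.~Marcus, and P.~Trow, \emph{Resolving maps and the dimension group for shifts of finite type}, Mem. Amer. Math. Soc. \textbf{70} (1987), no.~377.

\bibitem{BW}
M.~Boyle and J.~B. Wagoner, \emph{Positive algebraic $K$-theory and shifts of finite type}, in: Modern dynamical systems and applications, Cambridge University Press, 2004, 45--66.

\bibitem{GJ}
I.~P. Goulden and D.~M. Jackson, \emph{An inversion theorem for cluster decompositions of sequences with distinguished subsequences}, J. London Math. Soc. (2) \textbf{20} (1979), 567--576.

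\bibitem{Harbater}
D.~Harbater, \emph{Convergent arithmetic power series}, Amer. J. Math. \textbf{106} (1984), 801--846.

\bibitem{KOR}
K.~H. Kim, N.~S. Ormes, and F.~W. Roush, \emph{The spectra of nonnegative integer matrices via formal power series}, J. Amer. Math. Soc. \textbf{13} (2000), 773--806.

\bibitem{KMT}
B.~Kitchens, B.~Marcus, and P.~Trow, \emph{Eventual factor maps and compositions of closing maps}, Ergodic Theory Dynam. Systems \textbf{11} (1991), 85--113.

\bibitem{LM}
D.~Lind and B.~Marcus, \emph{An introduction to symbolic dynamics and coding}, Cambridge University Press, 1995.

\bibitem{Pal}
J.~P\'al, \emph{Zwei kleine Bemerkungen}, T\^ohoku Math. J. \textbf{6} (1914), 42--43.

\end{thebibliography}

\end{document}
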